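\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3.25cm]{geometry}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\L{\mathbb{L}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\ber{\P^{1,an}_{\L}}
\def\vphi{\varphi}
\def\bff{\boldsymbol{f}}
\def\bfM{\boldsymbol{M}}
\def\bfL{\boldsymbol{L}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Finiteness and hyperbolicity of rescaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kiwi proved that a holomorphic family, or a sequence, of complex rational maps of
degree $d$ has at most $2d-2$ dynamically independent rescaling limits with an
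infinite critical orbit. We control the postcritically finite limits as well.
A holomorphic family has only finitely many rescaling limits, and only finitely
many non-monomial ones even if all ramified base changes are allowed. The bounds
are linear in the order of vanishing of the resultant. This answers a question of
Kiwi in the case left open by Luo. For an arbitrary sequence, all but at most
$4d-4$ rescaling limits are both postcritically finite and hyperbolic. Examples
show that $4d-4$ cannot be lowered below $3d-4$, and that Kiwi's bound is attained
in every degree.
\end{abstract}

\maketitle

\section{Introduction}

The complex rational maps of degree $d$ form the complement $\Rat_d$ of the
resultant hypersurface in $\P^{2d+1}_\C$. As maps approach this hypersurface, an
iterate may still converge, in suitable moving coordinates, to a map of degree at
least two. Such a map is called a rescaling limit. Kiwi~\cite{Ki} showed that at
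most $2d-2$ dynamically independent rescaling limits fail to be postcritically
finite. For $d\ge3$ his theorem says nothing about the postcritically finite ones.
These are the subject of the present paper.

The examples in~\cite{Ki} with infinitely many rescaling limits produce monomials
$z^{\pm k}$, and Kiwi asked whether all but finitely many limits must be monomial.
Arfeux and Cui~\cite{AC} showed that for $d\ge3$ the number of non-monomial limits
has no bound in terms of $d$. Luo~\cite[Theorem 1.3]{Lu} then constructed sequences
with infinitely many. He observed that holomorphic families can have arbitrarily
many, and left open whether a holomorphic family can have infinitely many.
More recently, Favre and Gong~\cite{FG} extended Kiwi's theorem to limits defined
over non-Archimedean fields; their finiteness statement again concerns limits that
are not postcritically finite. For families of polynomials, Hsia, Nie and
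Wu~\cite{HNW} determined the possible periods and degrees of the limits.

We settle Luo's problem with an explicit bound. We also show that, for families and
sequences alike, the number of postcritically finite limits that are not hyperbolic
is bounded in terms of $d$ alone. The statements for families come first.

\subsection*{Holomorphic families}
We use the terminology of~\cite{Ki}, whose statements we cite by their numbers in
the arXiv version. A {\sf holomorphic family} $\{f_t\}$ of degree $d$ is a
holomorphic map from a neighborhood of $0\in\C$ to $\P^{2d+1}_\C$ with
$f_t\in\Rat_d$ for $t\ne0$. A {\sf moving frame} is a holomorphic family of degree
$1$. Convergence of rational maps will mean locally uniform convergence outside a
finite subset of $\P^1_\C$.

\begin{definition}
A moving frame $\{M_t\}$ is a {\sf rescaling} for $\{f_t\}$ if, for some $q\ge1$,
the maps $M_t^{-1}\circ f_t^q\circ M_t$ converge as $t\to0$ to a rational map $g$
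of degree at least $2$. The least such $q$ is the {\sf period}, and the
corresponding $g$ is the {\sf rescaling limit}. Two rescalings $\{M_t\}$ and
$\{L_t\}$ are {\sf dynamically dependent} if $L_t^{-1}\circ f_t^\ell\circ M_t$
converges to a non-constant map for some $\ell\ge0$.
\end{definition}

Write $f_t=P_t/Q_t$, where $P_t,Q_t$ are forms of degree $d$ whose coefficients are
holomorphic and do not all vanish at $t=0$. The {\sf order of degeneration} $r$ of
$\{f_t\}$ is the order of vanishing of their resultant at $t=0$. A rational map is
{\sf monomial} if it is M\"obius conjugate to $z^{\pm k}$ for some $k$.

\begin{introtheorem}\label{thm:finite}
Let $\{f_t\}$ be a holomorphic family of degree $d\ge2$ with order of degeneration $r$.
\begin{enumerate}
\item The family has at most $2d-1+r$ pairwise dynamically independent rescalings.
\item For every $m\ge1$, the family $\{f_{s^m}\}$ has at most $2d-1+(2d-2)r$ pairwise
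dynamically independent rescalings with non-monomial limits.
\end{enumerate}
\end{introtheorem}

The bound in (2) does not depend on $m$. By Luo's observation, its dependence on $r$
cannot be removed when $d\ge3$. For $d=4$, the growth in $r$ of the bound in (1) is
optimal up to a logarithmic factor (Section~\ref{sec:lattes}).

The next result does not involve $r$. For a rational map $g$, let $\delta(g)$ be the
number of grand orbits that contain a critical point with infinite forward orbit.
Let $\rho(g)$ be the number of repelling cycles on which some critical orbit lands.
We call $g$ {\sf hyperbolic postcritically finite} if every critical orbit lands on
a superattracting cycle. Every cycle of a postcritically finite map is repelling or
superattracting~\cite[Corollary 14.5]{Mi}, so this happens exactly when
$\delta(g)=\rho(g)=0$.

\begin{introtheorem}\label{thm:hyp}
Let $g_1,\dots,g_N$ be the limits of pairwise dynamically independent rescalings
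for a holomorphic family of degree $d\ge2$. Then
\[
\sum_{j=1}^N\delta(g_j)\le 2d-2\qquad\text{and}\qquad\sum_{j=1}^N\rho(g_j)\le 2d-2.
\]
In particular, all but at most $4d-4$ of the $g_j$ are hyperbolic postcritically finite.
\end{introtheorem}

The first inequality contains Kiwi's bound. It follows from his argument, with
critical orbits counted as in Epstein's version of the Fatou--Shishikura
inequality~\cite{Ep}. The second inequality needs a different argument. It shows,
for instance, that at most $2d-2$ of the limits are Latt\`es or Chebyshev maps.

\subsection*{Sequential rescalings}
Rescalings $\{M_n\}$ for a sequence $\{f_n\}\subset\Rat_d$, their periods and their
limits are defined in the same way, with $n\to\infty$ in place of $t\to0$. Let $q$
be the least common multiple of the periods of two rescalings $\{M_n\}$ and
$\{L_n\}$. They are {\sf dynamically dependent} if, for some $1\le\ell\le q$ and
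along some subsequence, both $L_n^{-1}\circ f_n^\ell\circ M_n$ and
$M_n^{-1}\circ f_n^{q-\ell}\circ L_n$ converge to non-constant maps.

\begin{introtheorem}\label{thm:seq}
Let $d\ge2$. In any collection of pairwise dynamically independent rescalings for a
sequence $\{f_n\}\subset\Rat_d$, all but at most $4d-4$ have hyperbolic
postcritically finite limits.

If moreover $f_n=f_{t_n}$, where $t_n\to0$ and $\{f_t\}$ is a holomorphic family with
order of degeneration $r$, then all but at most $2d-1+(2d-2)r$ have monomial limits.
\end{introtheorem}

\begin{introtheorem}\label{thm:examples}
For every $d\ge2$ there is a holomorphic family of degree $d$ with $3d-4$ pairwise
dynamically independent rescalings, of which $2d-2$ have limits that are not
postcritically finite and $d-2$ have the Latt\`es map $\frac i2(z+1/z)$ as limit.
\end{introtheorem}

Thus Kiwi's bound is sharp in every degree. The largest possible number of limits
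that are not hyperbolic postcritically finite lies between $3d-4$ and $4d-4$.
We do not determine its exact value for $d\ge3$.

\subsection*{Outline}
Section~\ref{sec:examples} contains the examples, including the perturbation behind
Theorem~\ref{thm:examples}. Section~\ref{sec:berkovich} recalls how rescalings
become periodic orbits in the Berkovich projective line. Theorem~\ref{thm:finite}
is proved in Section~\ref{sec:resultant} and Theorem~\ref{thm:hyp} in
Section~\ref{sec:critical}. In Section~\ref{sec:sequences} we pass between sequences
and families, and deduce Theorems~\ref{thm:seq} and~\ref{thm:examples}.

\section{Examples}\label{sec:examples}

The first two families below are taken from~\cite[Section 2]{Ki}. The third
construction raises the degree by one and creates three new rescalings.

\subsection{Latt\`es maps}\label{sec:lattes}
The family
\[
f_t(z)=\frac{(z^2-t)^2}{4z(z-1)(z-t)}
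\]
has order of degeneration $4$. Let $m=2^n-1$ with $n\ge2$, so that $\{f_{s^m}\}$ has
order of degeneration $r=4m$. For an even integer $0<j<m$, put $j'=\min(2j,2m-2j)$.
Then $s^{-j'}f_{s^m}(s^jz)\to-z^{\pm2}/4$. The integer $j'$ is again even and
between $0$ and $m$, and $j'\equiv\pm2j \pmod m$. Hence the $n$-th iterate of
$j\mapsto j'$ is the identity. So the frames $z\mapsto s^jz$ include at least
$(m-1)/(2n)$ dynamically independent rescalings. This number is comparable to
$r/\log r$. It also shows that monomial limits must be excluded in
Theorem~\ref{thm:finite}(2).

\subsection{Quadratic maps}\label{sec:quadratic}
For the rest of this section put
\[
\mu=\frac i2,\qquad \gamma_0=\frac\mu2-\frac{\mu^2}4,\qquad
\Lambda(z)=\mu\Big(z+\frac1z\Big).
\]
The polynomial $z^2+\gamma_0$ has an attracting fixed point of multiplier $\mu$, so it
is not postcritically finite. The multiplier of this fixed point of $z^2+\gamma$ is a
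local coordinate for $\gamma$ near $\gamma_0$. The critical orbits of the Latt\`es map
$\Lambda$ are $\pm1\mapsto\pm i\mapsto0\mapsto\infty$, and $\infty$ is a repelling
fixed point.

We call a cycle of a rational map {\sf admissible} if it has multiplier $\mu$ and some
non-critical point outside the cycle is mapped into it. In degree $2$ the second
condition follows from the first.

Consider the quadratic maps
\[
f_{a,t}(z)=t-\frac{1+t^2}{z}+\frac t{z^2}-at^5.
\]
Direct expansion gives
\[
t^{-1}f_{a,t}^2(tz)\to\frac{z^2+z-1}{z-1},\qquad
t^{-3}f_{a,t}^3(t^3z)=z^2+a+O(t),
\]
and the second expression is holomorphic in $(z,a,t)$ near $t=0$. The first limit
has a parabolic fixed point at $\infty$, so it is not postcritically finite. By the
implicit function theorem, there is a holomorphic function $a(t)$ with
$a(0)=\gamma_0$ such that $f_{a(t),t}$ has an admissible cycle of period $3$ for small
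$t\ne0$. The family $\{f_{a(t),t}\}$ has a rescaling of period $2$ with limit
$(z^2+z-1)/(z-1)$, and one of period $3$ with limit $z^2+\gamma_0$.

\subsection{Adding a pole}
We now insert a pole next to an admissible cycle. This joins two cycles with
reciprocal multipliers, as in Shishikura's construction of Herman rings~\cite{Sh}.
A similar perturbation is used in the non-Archimedean setting in~\cite{NM}. Here we
also steer the two new critical orbits.

\begin{proposition}\label{prop:pole}
Let $f\in\Rat_d$, $d\ge2$, have an admissible cycle of period $p\ge2$. Then there is
a holomorphic family $\{F_s\}$ of degree $d+1$ such that:
\begin{enumerate}
\item $F_s\to f$ as $s\to0$.
\item $\{F_s\}$ has a rescaling of period $p$ with limit $\Lambda$, and two rescalings
of period $2p+2$ with limits $z^2+\gamma_0$ and $z^2+1$.
\item $F_s$ has an admissible cycle of period $2p+2$ for all small $s\ne0$.
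\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_0\mapsto a_1\mapsto\dots\mapsto a_{p-1}$ be the cycle, and let $\omega$ be a
non-critical point outside it with $f(\omega)=a_0$. We may assume that these points
are finite and that $a_0=0$. The multiplier of an attracting, not superattracting,
cycle can be varied holomorphically by quasiconformal deformation~\cite[Section 4.1]{BF}.
So there are maps $f_\nu\in\Rat_d$, holomorphic in $\nu$ near $0$ and with $f_0=f$,
for which the cycle persists with multiplier $\mu+\nu$. After conjugating by
translations, $0$ remains on the cycle. For $(s,\nu,b)$ near the origin of $\C^3$, let
\[
F(z)=f_\nu(z)+\frac{f_\nu'(0)\,s^2}{z-sb}.
\]
This map has degree $d+1$ when $s\neq0$. We will choose $\nu$ and $b$ as holomorphic
functions of $s$ vanishing at $0$, so (1) will hold.

\smallskip\noindent\emph{The first rescaling.}
For $w\in\C^\times$ we have
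\[
F(s(b+w))=f_\nu(0)+sf_\nu'(0)\,(b+w+1/w)+O(s^2),
\]
while $F=f_\nu+O(s^2)$ near $a_1,\dots,a_{p-1}$. Therefore
\[
G(w):=s^{-1}F^p(s(b+w))-b=(\mu+\nu)(w+1/w)+(\mu+\nu-1)b+O(s).
\]
The function $G$ is holomorphic in $(w,s,\nu,b)$ near $\C^\times\times\{0\}$, and it
equals $\Lambda$ at the origin of the parameter space.

\smallskip\noindent\emph{The critical orbits.}
Let $c_\pm$ be the critical points of $G$ near $\pm1$, and let $\xi_\pm=G^2(c_\pm)$.
These are holomorphic functions of $(s,\nu,b)$. Since $\Lambda'(\pm i)=i$, for $s=0$
we have
\[
\xi_\pm=\pm2i\nu+(1+i)(\mu-1)b+\text{terms of higher order}.
\]
Hence $(s,\xi_+,\xi_-)$ are local coordinates at the origin. We put $\xi_\pm=sX_\pm$
and use $(s,X_+,X_-)$ as parameters, near the base point $(0,X_0,X_0)$ with
$X_0=f'(0)/(\omega-a_1)$. Note that $\nu=b=0$ when $s=0$. The function
\[
H(X):=F^2\big(s(b+sX)\big)=F\Big(f_\nu\big(s(b+sX)\big)+f_\nu'(0)/X\Big)
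\]
is holomorphic in $X$ near $X_0$ and in the parameters. For $s=0$ it equals
$f(a_1+f'(0)/X)$, which has a simple zero at $X_0$ because $f'(\omega)\neq0$. Put
\[
z_\pm=s(b+c_\pm),\qquad\theta_\pm=H(X_\pm)-z_\pm .
\]
It follows that $(s,\theta_+,\theta_-)$ are local coordinates centered at the base point.

\smallskip\noindent\emph{The other two rescalings.}
Write $G^2(c_\pm+u)=sX_\pm+\kappa_\pm u^2+O(u^3)$. At the base point,
$\kappa_\pm=\Lambda'(\pm i)\Lambda''(\pm1)/2\ne0$. Taking $u=s^2\zeta$, we obtain
\begin{align*}
F^{2p+2}(z_\pm+s^3\zeta)&=H\big(X_\pm+\kappa_\pm s^3\zeta^2+O(s^5)\big)\\
&=z_\pm+\theta_\pm+\kappa_\pm H'(X_\pm)\,s^3\zeta^2+O(s^5).
\end{align*}
Let $A_\pm\ne0$ be the value of $\kappa_\pm H'(X_\pm)$ at the base point. Set
$\theta_\pm=s^3\gamma_\pm/A_\pm$, with $\gamma_\pm$ bounded. In the coordinate $\zeta$
given by $z=z_\pm+s^3\zeta/A_\pm$, the map $F^{2p+2}$ becomes
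\[
\zeta\mapsto\zeta^2+\gamma_\pm+O(s),
\]
holomorphically in $(\zeta,s,\gamma_+,\gamma_-)$. Take $\gamma_-=1$. By the implicit
function theorem, we can choose $\gamma_+=\gamma_+(s)$ with $\gamma_+(0)=\gamma_0$ so
that the map with the sign $+$ has a fixed point near $\mu/2$ with multiplier exactly
$\mu$. This defines $\{F_s\}$. The three limits have degree $2$, so none of them is a
proper iterate, and the periods are those stated in (2).

Let $a'$ be the fixed point of $F_s^{2p+2}$ just obtained. As $s\to0$, the points
$F_s^k(a')$ with $0\le k\le2p$ tend to the cycle of $f$, while $F_s^{2p+1}(a')$ tends
to $\omega$. Hence $a'$ has period exactly $2p+2$. Since $a'\to0$ and $F_s\to f$ near
$a_{p-1}\neq0$, the point $a'$ has a non-critical preimage near $a_{p-1}$. This preimage
is not on the cycle of $a'$, because the one on the cycle is near $\omega$. This
proves (3).
\end{proof}

\section{Holomorphic families and the Berkovich line}\label{sec:berkovich}

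This section collects known material. See~\cite[Sections 3 and 4]{Ki} for a summary
and~\cite{BR} for details.

\subsection{The Berkovich projective line}
Let $\L$ be the completion of the field of formal Puiseux series in $t$, with
$|z|=\exp(-\ord z)$. Its Berkovich projective line $\ber$ is a compact Hausdorff tree.
The points of $\P^1_\L$ are endpoints, called {\sf rigid}. The branch points are the
{\sf type II} points. They are the points $\zeta(a,s)$ given by the closed balls with
center $a\in\L$ and radius $s\in\exp(\Q)$. We write $x_g=\zeta(0,1)$, and $|h|_x$ for
the absolute value of $h\in\L(z)$ at $x$. The path metric on the non-rigid points,
with $\dist(\zeta(a,s),\zeta(a,s'))=|\log(s/s')|$, is invariant under M\"obius maps.

For distinct rigid points $a=[a_0:a_1]$ and $b=[b_0:b_1]$, in coordinates of maximum
norm $1$, the segment $[x_g,a]\cap[x_g,b]$ has length
\[
(a|b):=\ord(a_0b_1-a_1b_0).
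\]

The components $U_v$ of $\ber\setminus\{x\}$ are indexed by the {\sf directions}
$v\in T_x$. A rigid point has one direction. At a type II point, $T_x$ is a complex
projective line. A non-constant $\vphi\in\L(z)$ extends to a continuous finite-to-one
map of $\ber$ that preserves the types of points. It has tangent maps
$T_x\vphi:T_x\to T_{\vphi(x)}$, which obey the chain rule. A type II point $x$ of
period $q$ is {\sf repelling} if its {\sf return map} $T_x\vphi^q$ has degree at least
$2$. We need the following facts, in which $x$ is of type II.

\begin{enumerate}
\item[(B1)] $T_x\vphi$ is a non-constant complex rational map. We have
$\vphi(x_g)=x_g$ if and only if the reduction $\widetilde\vphi$ is non-constant, and
then $T_{x_g}\vphi=\widetilde\vphi$.
\item[(B2)] For $v\in T_x$, the set $\vphi(U_v)$ is either $U_{T_x\vphi(v)}$ or all of
$\ber$. We call $v$ {\sf good} or {\sf bad} accordingly. Only finitely many directions
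at $x$ are bad.
\item[(B3)] If $v$ is bad, or is a critical point of $T_x\vphi$, then
$U_{T_x\vphi(v)}$ contains the image of a rigid critical point of
$\vphi$~\cite[Lemma 4.2]{Ki}.
\item[(B4)] If $x$ is a repelling periodic point and $U$ is a neighborhood of $x$, then
$\bigcup_n\vphi^n(U)$ omits at most two points of $\ber$.
\item[(B5)] If $v_k\in T_x$ are pairwise distinct and $z_k\in U_{v_k}$, then $z_k\to x$.
\item[(B6)] For $0\neq h\in\L(z)$, the function $\log|h|_{\zeta(0,s)}$ is continuous in
$s$ and consists of finitely many pieces $\alpha+k\log s$, with $\alpha\in\Q$ and
$k\in\Z$. Suppose $|h|_{x_g}=1$. The slope $k$ just below $s=1$ is the order of
$\widetilde h$ at $0$, and equals the number of zeros minus the number of poles of $h$
in $\{|z|<1\}$. The slope just above $s=1$ is minus the order of $\widetilde h$ at
$\infty$.
\end{enumerate}

\subsection{Rescalings as periodic points}
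Taking Taylor series turns a holomorphic family $\{f_t\}$ into a map
$\bff\in\C((t))(z)$. We use boldface in the same way for moving frames.

\begin{proposition}[{\cite[Proposition 3.4 and Lemma 3.7]{Ki}}]\label{prop:dictionary}
Let $\{f_t\}$ be a holomorphic family of degree at least $2$, let $\{M_t\}$ be a moving
frame, and put $x=\bfM(x_g)$.
\begin{enumerate}
\item $\{M_t\}$ is a rescaling of period $q$ if and only if $x$ is a repelling periodic
point of $\bff$ of period $q$. The rescaling limit is then conjugate to $T_x\bff^q$.
\item For each $\ell\ge0$ there is a moving frame $\{L_t\}$ with
$\bff^\ell(x)=\bfL(x_g)$. A moving frame has this property if and only if
$L_t^{-1}\circ f_t^\ell\circ M_t$ converges to a non-constant map.
\end{enumerate}
\end{proposition}

Thus dynamically independent rescalings give distinct repelling cycles of $\bff$.
The substitution $s=t^{1/m}$ only raises the absolute value to a fixed power. So the
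rescalings for $\{f_{s^m}\}$ also give repelling cycles of the same map $\bff$, and
independent ones give distinct cycles.

\subsection{Marked directions}
Fix $\vphi\in\L(z)$ of degree $d\ge2$. By a critical point of $\vphi$ we always mean a
rigid one, so there are at most $2d-2$. The {\sf postcritical points} of a map are the
images of its critical points under positive iterates. A direction $v$ is {\sf marked}
if $U_v$ contains a postcritical point of $\vphi$. The next lemma is extracted from the
proof of~\cite[Theorem 4.1]{Ki}.

\begin{lemma}\label{lem:marked}
Let $x$ be a type II point with $\vphi^n(x)=x$, and put $g=T_x\vphi^n$.
\begin{enumerate}
\item If $v\in T_x$ is marked, or bad for $\vphi^n$, or critical for $g$, then $g(v)$ is
marked. In particular, every postcritical point of $g$ is a marked direction.
\item If $v$ is marked and has infinite orbit under $g$, then there are a critical point
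$c$ of $\vphi$ and integers $m,k_0\geq0$ such that
$\vphi^{m+kn}(c)\in U_{g^{k_0+k}(v)}$ for all $k\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is bad or critical, apply (B3) to $\vphi^n$, whose critical values are
postcritical points of $\vphi$. If $v$ is marked and good, apply $\vphi^n$ to a
postcritical point in $U_v$. This proves (1). For (2), choose $k_0$ so that $g^k(v)$ is
good for $\vphi^n$ whenever $k\ge k_0$. By (1), $U_{g^{k_0}(v)}$ contains a postcritical
point $\vphi^m(c)$, and this point has the required orbit.
\end{proof}

\section{Periodic orbits and the resultant}\label{sec:resultant}

Let $\vphi\in\L(z)$ have degree $d\geq 2$, and let $\Gamma$ be the convex hull of the
finite set $\{x_g\}\cup\vphi^{-1}(x_g)$. We show that all but boundedly many repelling
cycles pass through $\Gamma$, and then count the places where they can do so. For
$x\ne x_g$, let $o(x)$ be the direction at $x$ that contains $x_g$.

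\begin{theorem}\label{thm:gamma}
At most $2d-2$ repelling type II cycles of $\vphi$ are disjoint from $\Gamma$.
\end{theorem}

The reason is that such a cycle behaves like a cycle of a polynomial, for which the
analogous finiteness is known (see~\cite{Tr,HNW}).

\begin{proof}
Let $\cO$ be a repelling cycle disjoint from $\Gamma$. For $x\in\cO$ put
$D_x=\ber\setminus U_{o(x)}$, and let $D_\cO=\bigcup_{x\in\cO}D_x$. This is a closed set
that does not contain $x_g$.

Let $x\in\cO$ and let $v\ne o(x)$ be a direction at $x$. Since $\Gamma$ is connected and
avoids $x$, it lies in $U_{o(x)}$. Hence $\vphi(U_v)$ does not contain $x_g$. By (B2),
$v$ is good and $T_x\vphi(v)\ne o(\vphi(x))$. This has two consequences. First,
$\vphi(D_\cO)\subset D_\cO$. Second, the return map at $x$ is a polynomial once $o(x)$
is placed at infinity. Its degree is at least $2$, so it has a critical value other
than $o(x)$. This direction is marked by Lemma~\ref{lem:marked}. Therefore $D_\cO$
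contains all sufficiently high iterates of some critical point of $\vphi$.

It remains to show that $D_\cO\cap D_{\cO'}=\emptyset$ for distinct such cycles.
Suppose that $z\in D_x\cap D_{x'}$ with $x\in\cO$ and $x'\in\cO'$. Then $x$ and $x'$
both lie on $[x_g,z]$. Exchanging them if necessary, $x'\in U_v$ for some direction
$v\ne o(x)$ at $x$. The iterates of $U_v$ stay in $D_\cO$, so they omit a neighborhood
of $x_g$. This contradicts (B4) at $x'$.
\end{proof}

Write $\vphi=P/Q$, where $P$ and $Q$ are forms of degree $d$ whose largest coefficient
has absolute value $1$. Let $r$ be the valuation of their resultant. The link between
$r$ and the preimages of $x_g$ used below is close to an estimate of Rumely and
Winburn~\cite{RW}.

\begin{lemma}\label{lem:count}
For each integer $e\ge1$, at most $er$ points $x\in\Gamma\setminus\{x_g\}$ satisfy
$\dist(x_g,x)\in\frac1e\Z$.
\end{lemma}

\begin{proof}
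Postcomposing $\vphi$ with a complex M\"obius map changes neither $\Gamma$ nor $r$.
So we may assume that $\widetilde\vphi$ is not identically $0$ or $\infty$, and that
$T_y\vphi(o(y))\notin\{0,\infty\}$ for every $y\in\vphi^{-1}(x_g)\setminus\{x_g\}$.

By the first assumption, each of $P$ and $Q$ has a coefficient of absolute value $1$.
By Gauss's lemma, each is a product of $d$ linear forms of norm $1$. If $a_1,\dots,a_d$
are the zeros and $b_1,\dots,b_d$ the poles of $\vphi$, the product formula for the
resultant gives
\[
r=\sum_{i,j}(a_i|b_j).
\]

Let $y\in\vphi^{-1}(x_g)\setminus\{x_g\}$. The map $T_y\vphi$ is onto, so by the second
assumption some direction other than $o(y)$ maps to $0$. By (B2) it contains a zero
$a_i$. Likewise some direction other than $o(y)$ contains a pole $b_j$. Thus
$[x_g,y]\subset[x_g,a_i]\cap[x_g,b_j]$. So $\Gamma$ is covered by the segments
$[x_g,a_i]\cap[x_g,b_j]$, which start at $x_g$ and whose lengths add up to $r$. A segment
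of length $\ell$ starting at $x_g$ contains at most $e\ell$ of the points being counted.
\end{proof}

The next lemma is where the discreteness of the valuation of $\C((t))$ enters.

\begin{lemma}\label{lem:lattice}
Suppose that $\vphi$ has coefficients in $\C((t))$. Then there are positive integers
$e_1,\dots,e_k$, with sum at most $2d-2$, that have the following property. If a
repelling type II cycle $\cO$ has a non-monomial return map at one of its points, then
$\dist(x_g,x)\in\bigcup_i\frac1{e_i}\Z$ for every $x\in\cO$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ be the sizes of the Galois orbits of the critical points over
$\C((t))$. The only extension of $\C((t))$ of degree $e$ is $\C((t^{1/e}))$. Hence every
postcritical point is defined over one of the fields $\C((t^{1/e_i}))$.

A complex rational map $g$ of degree at least $2$ is monomial if and only if
$g^{-1}(E)=E$ for some finite set $E$ with at least two points
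(see~\cite[Lemma 4.9]{Mi}). The return maps at two points of $\cO$ have the form
$h_1\circ h_2$ and $h_2\circ h_1$. If $E$ is such a set for the first, then
$h_1^{-1}(E)$ is one for the second. So the return map $g$ at every $x\in\cO$ is
non-monomial.

The set $E$ of postcritical points of $g$ has at least three elements. Indeed, $g$ has
at least two critical values. If $E$ had exactly two elements, then $g^{-1}(E)$ would
also have two, by the Riemann--Hurwitz formula. Since $g^{-1}(E)\supset E$, the map $g$
would be monomial.

By Lemma~\ref{lem:marked}, there are three marked directions at $x$. We may assume that
$x\ne x_g$. Choose postcritical points $a,b$ of $\vphi$ in two distinct directions
other than $o(x)$. Then $\dist(x_g,x)=(a|b)$. The points $a$ and $b$ lie in the same
direction at $x_g$. Replacing them by their inverses if necessary, we have
$|a|,|b|\le1$, and so $(a|b)=\ord(a-b)$. This exponent occurs in the series $a$ or in
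the series $b$. Hence it lies in some $\frac1{e_i}\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $\vphi=\bff$. Independent rescalings give distinct repelling cycles. By
Theorem~\ref{thm:gamma}, at most $2d-2$ of these cycles avoid $\Gamma$. At most one
contains $x_g$. Each of the others contains a point of $\Gamma\setminus\{x_g\}$.

(1) By Proposition~\ref{prop:dictionary}(2), such a point is $\bfL(x_g)$ for a moving
frame $\{L_t\}$. The Smith normal form over $\C[[t]]$ writes $\bfL$ as
$A\circ(z\mapsto t^kz)\circ B$, where $k\in\Z$ and the M\"obius maps $A,B$ fix $x_g$. So
$\dist(x_g,\bfL(x_g))$ is an integer. By Lemma~\ref{lem:count} there are at most $r$
such points.

(2) Now the cycles have non-monomial return maps. By Lemmas~\ref{lem:lattice}
and~\ref{lem:count}, there are at most $\sum_ie_ir\le(2d-2)r$ possible points.
\end{proof}

The proof of (2) applies to any map whose coefficients are formal Puiseux series, since
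these lie in a single field $\C((t^{1/m}))$. Such a map therefore has only finitely many
repelling type II cycles with non-monomial return maps. We make no claim for maps whose
coefficients lie only in the completion $\L$.

\section{Periodic orbits and critical orbits}\label{sec:critical}

In this section we assign critical points of $\vphi$ to the objects counted by $\delta$
and $\rho$.

\begin{theorem}\label{thm:berkovich}
Let $\vphi\in\L(z)$ have degree $d\ge2$. Let $x_1,\dots,x_N$ be repelling type II
periodic points in distinct cycles, with periods $q_j$ and return maps
$g_j=T_{x_j}\vphi^{q_j}$. Then $\sum_j\delta(g_j)\le2d-2$ and $\sum_j\rho(g_j)\le2d-2$.
\end{theorem}

When $g_j$ is postcritically finite, the cycle of $x_j$ need not attract any critical
point. We will leave $x_j$ in a repelling periodic direction and travel along a periodic
segment. Seen from the other end, the segment is an attracting direction, and there we
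find a critical orbit. That multipliers are inverted along fixed segments is known from
the work of Rumely~\cite{Ru} and of Faber and Patra~\cite{FP}. We prove directly what we
need.

\begin{definition}
An {\sf axis} is a segment $[x,y]$, where $x$ is a repelling type II periodic point and
$y\ne x$ is rigid or of type II, with the following property. Some iterate $\psi$ of
$\vphi$ fixes every point of $[x,y]$, and $T_z\psi$ is a M\"obius map of infinite order
at every type II point $z\in\,]x,y[$.
\end{definition}

\begin{lemma}\label{lem:unique}
The image of an axis $[x,y]$ is the axis $[\vphi(x),\vphi(y)]$. If two axes $[x,y]$ and
$[x',y]$ leave $y$ in the same direction, then $x=x'$.
\end{lemma}

\begin{proof}
Since $\psi$ is the identity on $[x,y]$, the map $\vphi$ is injective there. So it maps
$[x,y]$ onto $[\vphi(x),\vphi(y)]$, which $\psi$ fixes pointwise. At an interior type II
point $z$, the map $T_z\vphi$ has degree $1$ and conjugates $T_z\psi$ to
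$T_{\vphi(z)}\psi$. This proves the first assertion.

For the second, take an iterate $\psi$ that works for both axes. Their intersection is a
segment $[z,y]$ with $z$ of type II. If $z\notin\{x,x'\}$, then $T_z\psi$ fixes the three
directions containing $x$, $x'$ and $y$. This is impossible for a M\"obius map of infinite
order. So, say, $z=x$. As $x$ is repelling, it is not interior to $[x',y]$. Hence $x=x'$.
\end{proof}

Let $y$ be a periodic point and $w\in T_y$. We say that a critical point $c$
{\sf converges to $(y,w)$} in either of two situations. In the first, $y$ is rigid and is
an iterate of $c$. In the second, $y$ is of type II, and there are $m\geq 0$, $n\geq 1$
and pairwise distinct directions $w_k\in T_y$ such that
\begin{equation}\label{eq:converge}
\vphi^{m+kn}(c)\in U_{w_k}\ \text{ for all }k\ge0,\qquad
w_k\to w\ \text{ in the Riemann sphere }T_y .
\end{equation}
In both situations the orbit of $c$ accumulates exactly on the cycle of $y$, by (B5) and
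continuity.

\begin{lemma}\label{lem:exist}
Let $x$ be a repelling type II periodic point. Let $u\in T_x$ be a marked direction that
is a repelling periodic point of the return map. Then there are an axis $[x,y]$ with
$y\in U_u$ and a critical point that converges to $(y,w)$, where $w$ is the direction at
$y$ containing $x$.
\end{lemma}

\begin{proof}
Let $\psi$ be an iterate of $\vphi$ that fixes $x$ and $u$. Let $\lambda\in\C$ be the
multiplier of $T_x\psi$ at $u$; its complex modulus is greater than $1$. Choose a
coordinate in which $x=x_g$ and $u=0$. The reduction of $\psi(z)-z$ is non-zero and
vanishes at $0$. By (B6), $\psi$ has a fixed point in $\{|z|<1\}$. After a translation,
$\psi(0)=0$. Put
\[
H(z)=\psi(z)/z-\lambda .
\]
The reduction of $H$ vanishes at $0$, and it is non-zero because
$\deg\widetilde\psi\ge2$. By (B6), $|H|_{\zeta(0,s)}<1$ for $s<1$ close to $1$. Let
$s_0\in[0,1)$ be the least number such that this inequality holds for all $s_0<s<1$. By
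(B6) again, either $s_0=0$, or $s_0\in\exp(\Q)$ and $|H|_{\zeta(0,s_0)}=1$.

For $b\in\L$ with $s_0<|b|<1$, the map $\psi(bz)/b=z(\lambda+H(bz))$ has reduction
$\lambda z$. So $\psi$ fixes $\zeta(0,|b|)$, with tangent map $z\mapsto\lambda z$, and
$\infty$ is the direction containing $x$. By continuity, $\psi$ fixes $[x,\zeta(0,s_0)]$
pointwise. Hence $[x,y]$ is an axis for every rigid or type II point
$y\in\,]x,\zeta(0,s_0)]$.

\smallskip\noindent\emph{Case $s_0=0$.}
Since $u$ is marked, there is a postcritical point $a$ with $|a|<1$. If $a=0$, take
$y=0$. Otherwise take $y=\zeta(0,|a|)$. The direction at $y$ containing $a$ is marked and
is a point of $\C^\times$. Its orbit under $z\mapsto\lambda z$ is infinite and tends to
$\infty$. Now apply Lemma~\ref{lem:marked}(2).

\smallskip\noindent\emph{Case $s_0>0$.}
Take $y=\zeta(0,s_0)$, and choose $b$ with $|b|=s_0$. The reduction $h$ of $H(bz)$ is
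non-zero, and $h(\infty)=0$ by (B6). Hence
\[
g(z):=T_y\psi(z)=z(\lambda+h(z))
\]
fixes $w=\infty$ with multiplier $1/\lambda$. This fixed point is attracting and not
superattracting. By Lemma~\ref{lem:marked}(2), it suffices to find a marked direction
whose orbit under $g$ is infinite and tends to $\infty$.

If $\deg g\ge2$, then $g$ has a critical point with such an orbit, by Fatou's
theorem~\cite[Lemma 8.5]{Mi}. Its image is marked. If $\deg g=1$, then
$g(z)=\lambda z+\beta$, with $\beta\ne0$ because $h\ne0$. The direction $0$ contains the
fixed point $0$ of $\psi$, but is not fixed by $g$. So it is bad, and $\beta=g(0)$ is
marked. As $\beta$ is not a fixed point of $g$, its orbit is infinite and tends to
$\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:berkovich}]
\emph{The first inequality.}
In each grand orbit counted by $\delta(g_j)$, choose a critical value $v$ of $g_j$.
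Lemma~\ref{lem:marked} gives a critical point $c$ of $\vphi$ and integers $m,k_0$ with
\[
\vphi^{m+kq_j}(c)\in U_{g_j^{k_0+k}(v)}\qquad(k\ge0).
\]
Suppose that the same $c$ arises from $j',v',m'$. The orbit of $c$ accumulates exactly on
the cycle of $x_j$, so $j'=j$. Both $\vphi^{m+kq_j}(c)$ and $\vphi^{m'+kq_j}(c)$ tend to
$x_j$, so $m\equiv m'\pmod{q_j}$. Hence some iterate of $c$ lies in
$U_{g_j^a(v)}\cap U_{g_j^b(v')}$ for some $a,b\ge0$. Thus $g_j^a(v)=g_j^b(v')$, and the
two grand orbits coincide. So distinct grand orbits receive distinct critical points.

\smallskip\noindent\emph{The second inequality.}
In each cycle counted by $\rho(g_j)$, choose a point $u$. It is marked by
Lemma~\ref{lem:marked}. Lemma~\ref{lem:exist} gives an axis $[x_j,y]$ and a critical
point $c$ converging to $(y,w)$. Suppose that the same $c$ arises from $u'$, with axis
$[x_{j'},y']$ and pair $(y',w')$. We claim that, after exchanging the two if necessary,
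there is $\ell\ge0$ with
\[
\vphi^\ell(y)=y',\qquad T_y\vphi^\ell(w)=w'.
\]
The points $y$ and $y'$ lie in the same cycle, which proves the claim if they are rigid.
Otherwise, passing to subsequences, we may assume that \eqref{eq:converge} holds for both
pairs with the same $n$, and that $\ell=m'-m\ge0$. By continuity,
$\vphi^\ell(y)=\lim_k\vphi^{m'+kn}(c)=y'$. For large $k$, the direction $w_k$ is good for
$\vphi^\ell$, and so $w_k'=T_y\vphi^\ell(w_k)$. Letting $k\to\infty$ proves the claim.

Thus $\vphi^\ell([x_j,y])$ and $[x_{j'},y']$ are axes that leave $y'$ in the same
direction. By Lemma~\ref{lem:unique} they coincide. Hence $\vphi^\ell(x_j)=x_{j'}$ and
$T_{x_j}\vphi^\ell(u)=u'$. It follows that $j=j'$, that $q_j$ divides $\ell$, and that $u$
and $u'$ lie in the same cycle of $g_j$. So distinct cycles receive distinct critical
points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
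By Proposition~\ref{prop:dictionary}, the two inequalities follow from
Theorem~\ref{thm:berkovich} applied to $\bff$. Each limit $g_j$ that is not hyperbolic
postcritically finite has $\delta(g_j)+\rho(g_j)\ge1$, so there are at most $4d-4$ of them.
\end{proof}

\section{From sequences to families and back}\label{sec:sequences}

If maps of degree $D$ tend to a point of $\P^{2D+1}_\C$, then they converge, in our sense,
to the map obtained from that point by cancelling common factors~\cite[Lemma 5.1]{Ki}. We
use this repeatedly. The following is a form of~\cite[Proposition 6.1]{Ki}, and we include
a short proof.

\begin{proposition}\label{prop:transfer}
Let $\{M_{j,n}\}$, $1\le j\le N$, be rescalings for $\{f_n\}\subset\Rat_d$ with periods
$q_j$ and limits $g_j$. Then there are a holomorphic family $\{f_t\}$ of degree $d$ and
moving frames $\{M_{j,t}\}$ such that $M_{j,t}^{-1}\circ f_t^{q_j}\circ M_{j,t}\to g_j$.
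If the given rescalings are pairwise dynamically independent, so are the $\{M_{j,t}\}$.
\end{proposition}

\begin{proof}
Embed $X=\Rat_d\times(\Rat_1)^N$ in a product of projective spaces, as the graph of the
regular map
\[
(f,M_1,\dots,M_N)\mapsto\big(M_j^{-1}\circ f^k\circ M_i\big)_{1\le i,j\le N,\ 0\le k\le q_1\cdots q_N}.
\]
Then $X$ is Zariski open and dense in its closure $\overline X$. A subsequence of
$(f_n,M_{1,n},\dots,M_{N,n})$ converges to some $\xi\in\overline X$. Take an irreducible
curve in $\overline X$ through $\xi$ that meets $X$, and parametrize one of its branches at
$\xi$. This gives a holomorphic family and $N$ moving frames. Each composition
$M_j^{-1}\circ f^k\circ M_i$ in the list above has the same limit as $t\to0$ as along the
subsequence. This proves the first assertion.

Suppose that $\{M_{i,t}\}$ and $\{M_{j,t}\}$ are dependent, and let $q$ be the least common
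multiple of $q_i$ and $q_j$. The points $x_i=\bfM_i(x_g)$ and $x_j=\bfM_j(x_g)$ lie in one
cycle, whose period divides $q$. So $\bff^\ell(x_i)=x_j$ and $\bff^{q-\ell}(x_j)=x_i$ for
some $1\le\ell\le q$. By Proposition~\ref{prop:dictionary}(2), the two corresponding
compositions have non-constant limits. Hence $\{M_{i,n}\}$ and $\{M_{j,n}\}$ are dependent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
It suffices to consider finitely many rescalings. In Proposition~\ref{prop:transfer}, each
$g_j$ is an iterate of the rescaling limit of $\{M_{j,t}\}$. Iterates of a hyperbolic
postcritically finite map are again of this kind. So the first assertion follows from
Theorem~\ref{thm:hyp}.

Now let $f_n=f_{t_n}$, and let $\{M_n\}$ be a rescaling with period $q$ and limit $g$. As
in~\cite[Lemma 5.8]{Ki}, choose three points of a repelling cycle of $g$, of some period
$p\geq3$, along which the convergence is locally uniform. They are the limits of points
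$M_n^{-1}(z_{i,n})$, $i=1,2,3$, where $f_n^{pq}(z_{i,n})=z_{i,n}$. Let $L_n$ be the M\"obius
map sending $0,1,\infty$ to $z_{1,n},z_{2,n},z_{3,n}$. Then $M_n^{-1}\circ L_n$ converges to
a M\"obius map. Replacing $M_n$ by $L_n$ therefore conjugates the limit and does not affect
independence.

For a suitable $m$, the fixed points of $f_{s^m}^{pq}$ are given near $s=0$ by finitely many
holomorphic maps to $\P^1_\C$. Write $t_n=s_n^m$. After passing to a subsequence, each
$z_{i,n}$ is the value at $s_n$ of one of these maps. Thus $L_n=L_{s_n}$ for a moving frame
$\{L_s\}$. We can do this for all the rescalings at once, with a single $m$.

The limit of a holomorphic family as $s\to0$ can be computed along $s_n$. So the frames
obtained are rescalings for $\{f_{s^m}\}$. They are pairwise independent, by the last
paragraph of the proof of Proposition~\ref{prop:transfer}. If $g$ is not monomial, then
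neither is the rescaling limit of $\{L_s\}$, since $g$ is conjugate to one of its iterates.
Theorem~\ref{thm:finite}(2) now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Put $p_2=3$ and $p_{k+1}=2p_k+2$. We prove by induction on $d$ that there is a sequence
$\{f_n\}\subset\Rat_d$ such that each $f_n$ has an admissible cycle of period $p_d$, and
$\{f_n\}$ has rescalings with the following periods and limits:
\[
\begin{array}{lll}
\text{period} & \text{limit} & \text{range}\\ \hline
2 & (z^2+z-1)/(z-1) & \\
p_k & z^2+\gamma_0 & 2\le k\le d\\
p_k & z^2+1 & 3\le k\le d\\
p_k & \Lambda & 2\le k\le d-1.
\end{array}
\]
The case $d=2$ is Section~\ref{sec:quadratic}.

Given such a sequence in degree $d$, apply Proposition~\ref{prop:pole} to each $f_n$ to
obtain a family $\{F_{n,s}\}$. Fix $n$ and let $s\to0$. For each old rescaling $\{M_n\}$ of
period $q$,
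\[
M_n^{-1}\circ F_{n,s}^q\circ M_n\to M_n^{-1}\circ f_n^q\circ M_n .
\]
In the three new frames, the appropriate iterates of $F_{n,s}$ converge to $\Lambda$,
$z^2+\gamma_0$ and $z^2+1$. Each of these convergences, and each convergence defining an old
rescaling, holds outside a finite set. Choose distinct points $z_1,z_2,\dots$ outside all
these countably many sets.

Now choose $s_n\neq0$ so small that $F_{n,s_n}$ has an admissible cycle of period
$p_{d+1}$, and that all the above limits in $s$ are attained to within spherical distance
$1/n$ at $z_1,\dots,z_n$. Then each rescaled iterate of $F_{n,s_n}$ converges to the desired
map at every $z_k$. Pass to a subsequence along which these rescaled iterates converge in
their projective spaces. Their limits agree with the desired maps at infinitely many points,
so they are the desired maps. These have degree $2$ and are not proper iterates, so the
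periods are as listed. This completes the induction.

Proposition~\ref{prop:transfer} now gives a holomorphic family of degree $d$ with rescalings
having the same periods and limits. Two dependent rescalings have the same period, and limits
conjugate to $h_1\circ h_2$ and $h_2\circ h_1$ for some non-constant $h_1,h_2$. If the limits
have degree $2$, one of $h_1,h_2$ is a M\"obius map, so the limits are conjugate. The maps
$\Lambda$, $z^2+\gamma_0$ and $z^2+1$ are pairwise non-conjugate. Hence the listed rescalings
are pairwise independent. The first three rows give $1+(d-1)+(d-2)=2d-2$ limits that are not
postcritically finite, and the last row gives $d-2$ copies of $\Lambda$.
\end{proof}

\end{document}
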